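\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm, amsfonts}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{exam}[subsection]{Example}
\newtheorem{ques}[subsection]{Question}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cx}{\mathrm{cx}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ot}{\otimes}
\newcommand{\om}{\omega}
\newcommand{\ve}{\varepsilon}
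\newcommand{\qn}[1]{\langle #1\rangle}

\title{Parallel cocycles for Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C08, 16E40, 20F55}

\begin{document}

\begin{abstract}
We construct Hochschild cocycles on the Hecke algebra of any Coxeter group, which deform and extend a wall-counting cocycle of Yun. With them we prove that the cohomology of Hecke algebras is finitely generated, in all types, in all characteristics and for all parameters. For a finite Coxeter group at a root of unity in characteristic zero, we also determine the Krull dimension of the cohomology ring.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $(W,S)$ be a Coxeter system with $S$ finite, and write $|w|$ for the length of $w\in W$. Let $k$ be a commutative ring, and let $a_s,b_s\in k$ depend only on the conjugacy class of $s\in S$. The {\em Hecke algebra} $H$ has a $k$-basis $\{T_w\}_{w\in W}$, with $T_xT_y=T_{xy}$ when $|xy|=|x|+|y|$, and
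\begin{equation*}
T_s^2=a_sT_s+b_s.
\end{equation*}
The choice $(a_s,b_s)=(q_s-1,q_s)$ gives the Iwahori--Hecke algebras, among them the group algebra and the $0$-Hecke algebra. The choice $(0,0)$ gives the nilCoxeter algebra.

The cohomology of a finite group is finitely generated, by the theorem of Evens and Venkov \cite{Ev,Ve}. Their proofs use tensor products of representations or classifying spaces, and $H$ has neither. Our first result is that the theorem nevertheless holds for every Hecke algebra. Let $r$ be the largest rank of a finite standard parabolic subgroup of $W$, so that $r=|S|$ if $W$ is finite.

\begin{theorem}\label{th:fg}
There are classes $c_i\in\HH^{2i}(H)$, $1\le i\le r$, with the following properties whenever $k$ is Noetherian.
\begin{enumerate}
\item If $M$ is an $H$-bimodule which is finitely generated over $k$, then $\HH^*(H,M)$ is a finitely generated $k[c_1,\dots,c_r]$-module. In particular, $\HH^*(H)$ is a finitely generated $k$-algebra when $W$ is finite.
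\item If $N$ and $M$ are $H$-modules which are finitely generated over $k$, and $N$ is projective over $k$, then $\Ext^*_H(N,M)$ is a finitely generated $k[c_1,\dots,c_r]$-module.
\end{enumerate}
\end{theorem}

Our second result is an analogue of Quillen's theorem \cite{Qu} that the Krull dimension of the mod $p$ cohomology of a finite group is its $p$-rank.

\begin{theorem}\label{th:dim}
Let $W$ be finite, let $k$ be a field of characteristic zero, and let $(a_s,b_s)=(q-1,q)$ for all $s$, where $q\in k^\times$ has finite order $\ell\ge2$. Let $\one$ be the one-dimensional module on which $T_s$ acts by $q$. Then the Krull dimension of the $k[c_1,\dots,c_r]$-module $\Ext^*_H(\one,\one)$, which is also the complexity of $\one$, equals the number of degrees of $W$ divisible by $\ell$.
\end{theorem}

The closest earlier results concern classical types over a field of characteristic zero. Benson, Erdmann and Mikaelian \cite{BEM} computed $\Ext^*_H(\one,\one)$ in type $A$, and in types $B$ and $D$ for odd $\ell$. Linckelmann \cite{Li} proved that $\HH^*(H)$ is finitely generated in the same cases, and Nakano and Xiang \cite{NX} developed the resulting support varieties. See also \cite{SS} for tame Hecke algebras, and \cite{Be} for the nilCoxeter algebra of type $A$. To our knowledge, finite generation had remained open in general for the exceptional types, for even $\ell$ in types $B$ and $D$, and in positive characteristic even in type $A$. Theorem \ref{th:fg} covers all of these. It verifies the finiteness hypotheses of the theory of support varieties \cite{SnS,EHSST} for all Hecke algebras of finite Coxeter groups over a field.

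The classes $c_i$ come from an idea of Yun \cite{Y}. He obtains cocycles $\epsilon^W_n$ on $W$ by multiplying $n$ wall-crossing functions attached to the {\em same} wall, and then summing over the walls. Thus $\epsilon^W_2$ counts the walls crossed by both of two consecutive minimal galleries. We replace walls by intersections of walls of codimension $i$, and count pairs of $i$-dimensional cells that cross the same intersection. This count still makes sense for $H$, and it is still a cocycle (\S\ref{s:par}). The complex on which it is defined is set up in \S\ref{s:cell}. The two theorems are proved in \S\ref{s:fg} and \S\ref{s:dim}. One case that our method does not reach is the following.

\begin{ques}
Does Theorem \ref{th:fg} hold for the Hecke algebras of complex reflection groups?
\end{ques}

\subsection{Notation}\label{ss:not}
Unadorned tensor products are over $k$, and $k$ acts centrally on all bimodules. For $J\subset S$ we have the subgroup $W_J$, its Hecke algebra $H_J\subset H$, and the set $W^J$ of elements $x$ that are minimal in $xW_J$. We call $J$ {\em spherical} if $W_J$ is finite, and then $w_J$ is its longest element.

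Let $V$ be the geometric representation of $W$ over $\RR$, with simple roots $\alpha_s$, and let $V_J$ be the span of $\{\alpha_s\}_{s\in J}$. Fix a total order on $S$, and let $o_J\in\bigwedge^{|J|}V$ be the wedge product of the $\alpha_s$, $s\in J$, in this order. If $K=J\sqcup\{s\}$, the sign $\ve(K,J)$ is defined by $o_K=\ve(K,J)\,\alpha_s\wedge o_J$. If two nonzero multivectors satisfy $o=\pm o'$, we denote this sign by $o/o'$.

We use the standard facts on double cosets \cite[\S2.3]{AB}. Each double coset $W_IwW_J$ has a unique element $e$ of minimal length. Every element of it can be written as $uev$ with $u\in W_I$, $v\in W_J$ and $|uev|=|u|+|e|+|v|$. Moreover (Kilmoyer's theorem)
\begin{equation}\label{Kil}
W_I\cap eW_Je^{-1}=W_{I\cap eJe^{-1}}.
\end{equation}
If $s\in J$ and $ese^{-1}=s'\in S$, then $e\alpha_s=\alpha_{s'}$, since $e\alpha_s$ is a positive root.

\section{The cell resolution}\label{s:cell}

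In this section we resolve the bimodule $H$ by bimodules induced from finite parabolic subalgebras. For a group algebra this is the cellular chain complex of the Davis complex \cite{Da}. For finite $W$ and invertible parameters it is, up to duality, the two-sided Coxeter complex of Linckelmann and Schroll \cite{LS}, whose one-sided versions go back to Deodhar \cite{De} and Kato \cite{Ka}. We give a direct treatment valid for all parameters.

\begin{defn}
View $H\ot H$ as a bimodule by $h_1(h\ot h')h_2=h_1h\ot h'h_2$. For spherical $J$, put
\begin{equation*}
\om_J=\sum_{x\in W_J}(-1)^{|x|}\,T_x\ot T_{x^{-1}w_J},\qquad C_J=H\om_JH\subset H\ot H.
\end{equation*}
\end{defn}

\begin{lemma}\label{l:omega}
Let $J$ be spherical.
\begin{enumerate}
\item There is an involutive automorphism $\theta_J$ of $H_J$ with $\theta_J(T_s)=a_s-T_{w_Jsw_J}$ for $s\in J$. We have $u\om_J=\om_J\theta_J(u)$ for all $u\in H_J$.
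\item The elements $T_x\om_J$, $x\in W^J$, form a basis of $C_J$ as a right $H$-module. Hence $C_J=H\ot_{H_J}(\om_JH)$.
\item If $K\supset J$ is spherical, then $C_K\subset C_J$. More precisely,
\begin{equation*}
\om_K=\sum_{x\in W_K\cap W^J}(-1)^{|x|}\,T_x\,\om_J\,T_{w_Jx^{-1}w_K}.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in W^J$ and $h\in H$ we have
\begin{equation}\label{lead}
T_x\om_Jh\in(-1)^{|w_J|}\,T_{xw_J}\ot h+\sum_{|w|<|xw_J|}T_w\ot H.
\end{equation}
So the elements in (2) are linearly independent over $H$.

(1) Let $s\in J$ and $s^*=w_Jsw_J$. Group the terms of $\om_J$ in pairs $\{x,sx\}$ with $|sx|>|x|$, and put $y=x^{-1}sw_J$. Such a pair contributes $(-1)^{|x|}p$, where $p=T_x\ot T_yT_{s^*}-T_sT_x\ot T_y$. Now
\begin{equation*}
T_s\,p=T_sT_x\ot T_yT_{s^*}-a_sT_sT_x\ot T_y-b_sT_x\ot T_y=p\,(a_s-T_{s^*}).
\end{equation*}
Thus $T_s\om_J=\om_J(a_s-T_{s^*})$. Since $h\mapsto\om_Jh$ is injective, the rule $u\om_J=\om_J\theta_J(u)$ defines an algebra endomorphism of $H_J$. Its square fixes each $T_s$.

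(2) By (1), the elements $T_x\om_J$ also span $C_J$.

(3) Write an element of $W_K$ as $xu$ with $x\in W_K\cap W^J$ and $u\in W_J$. Then $(xu)^{-1}w_K=(u^{-1}w_J)(w_Jx^{-1}w_K)$. The lengths of the two factors are $|w_J|-|u|$ and $|w_K|-|w_J|-|x|$, so they add.
\end{proof}

Let $C_n$ be the direct sum of the $C_J$ over all spherical $J$ with $|J|=n$. Define $\partial:C_n\to C_{n-1}$ by taking, as its component $C_K\to C_J$, the inclusion multiplied by $\ve(K,J)$ if $J\subset K$, and zero otherwise. Then $\partial^2=0$, as for a simplex. Multiplication $C_0=H\ot H\to H$ kills $\om_{\{s\}}=1\ot T_s-T_s\ot1$, so it is an augmentation of the complex $C$.

\begin{prop}\label{p:res}
The augmentation $C\to H$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
Filter $H\ot H$ by the submodules $\bigoplus_{|w|\le m}T_w\ot H$, and give each $C_J$ the induced filtration. Let $R(w)=\{s\in S:|ws|<|w|\}$. This set is spherical, and $w\in W^Jw_J$ if and only if $J\subset R(w)$. By \eqref{lead},
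\begin{equation*}
\gr_mC_J=\bigoplus_{|w|=m,\ J\subset R(w)}T_w\ot H.
\end{equation*}
So $\gr_mC$ is the direct sum, over $|w|=m$, of the augmented chain complexes of the simplices with vertex set $R(w)$ and coefficients in $H$. It is acyclic for $m>0$. Finally $\gr_0C=1\ot H$ maps isomorphically onto $H$.
\end{proof}

\subsection{Facets}
Let $K$ be spherical. A {\em facet} of $K$ is a pair $F=(J,x)$ with $J\subset K$, $|J|=|K|-1$ and $x\in W_K\cap W^J$. We attach to it
\begin{equation*}
\bar x=w_Jx^{-1}w_K,\quad W_F=xW_Jx^{-1},\quad \ve_F=\ve(K,J)(-1)^{|x|},\quad o_F=\ve_F\,xo_J.
\end{equation*}
The element $\bar x$ is minimal in $W_J\bar x$, and we have $|x|+|\bar x|=|w_K|-|w_J|$ and $\bar x^{-1}W_J\bar x=w_KW_Fw_K$. By Lemma \ref{l:omega}(3),
\begin{equation}\label{bd}
\partial\om_K=\sum_{F=(J,x)}\ve_F\,T_x\,\om_J\,T_{\bar x}.
\end{equation}
All cancellations below come from the fact that facets occur in opposite pairs.

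\begin{lemma}\label{l:opp}
Let $F=(J,x)$ be a facet of $K$, and put $F^*=(w_KJw_K,\,xw_Jw_K)$.
\begin{enumerate}
\item $F^*$ is a facet, and the set of roots $\{x\alpha_s\}_{s\in J}$ is the same for $F$ and for $F^*$.
\item $F^*$ is the only facet other than $F$ with group $W_F$, and $o_{F^*}=-o_F$.
\item If $W_F=W_L$ with $L\subset K$, then the pairs $(x,\bar x)$ attached to $F$ and $F^*$ are $(1,w_Lw_K)$ and $(w_Lw_K,1)$, in some order.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $s\in J$ we have $xw_Jw_K\,\alpha_{w_Ksw_K}=-xw_J\alpha_s=x\alpha_{w_Jsw_J}$, and this root is positive.

(2) Let $\{\varpi_s\}_{s\in K}$ be the basis of $V_K^*$ dual to the simple roots. Put $\xi_F=x\varpi_s$, where $K-J=\{s\}$. The map $F\mapsto\RR_{>0}\xi_F$ is a bijection from the facets to the rays of the Coxeter fan of $W_K$. The stabilizer of $\xi_F$ is $W_F$, and the fixed space of $W_F$ is the line $\RR\xi_F$. So at most two facets have the group $W_F$. Since $w_K\varpi_{w_Ksw_K}=-\varpi_s$, we have $\xi_{F^*}=-\xi_F$. This gives the first assertion. The contraction of $o_K$ with $\varpi_s$ is $\ve(K,J)o_J$, and $xo_K=(-1)^{|x|}o_K$. Hence $o_F$ is the contraction of $o_K$ with $\xi_F$, which gives the second.

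(3) By (2), the two facets are $(L,1)$ and $(L,1)^*$.
\end{proof}

\section{Parallel cocycles}\label{s:par}

Let $Q=C\ot_HC$. Like $C$, it is a bounded complex of bimodules which are free as right modules, and its augmentation $Q\to H$ is a quasi-isomorphism. We write $\om_Ih\om_J$ for $\om_Ih\ot\om_J\in C_I\ot_HC_J$. By Lemma \ref{l:omega}, this bimodule is generated by the elements $\om_IT_e\om_J$ with $e$ minimal in $W_IeW_J$. A bimodule map from $C_I\ot_HC_J$ to $H$ is the same as a $k$-linear map $f:H\to H$, giving the image $f(h)$ of $\om_Ih\om_J$, such that
\begin{equation}\label{tw}
f(uhv)=\theta_I(u)f(h)\theta_J(v)\qquad(u\in H_I,\ v\in H_J).
\end{equation}

Call a double coset $W_IwW_J$ {\em parallel} if $wW_Jw^{-1}=W_I$. It then equals $W_Iw=wW_J$. By \eqref{Kil}, its minimal element $d$ satisfies $dJd^{-1}=I$, and therefore $do_J=\pm o_I$.

\begin{defn}\label{d:phi}
For $i\ge1$, let $\phi_i:Q_{2i}\to H$ be the bimodule map which vanishes on $C_I\ot_HC_J$ unless $|I|=|J|=i$, and in that case is given, for $d$ minimal in $W_IdW_J$, by
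\begin{equation*}
\phi_i(\om_IT_d\om_J)=\begin{cases}(do_J/o_I)\,T_d,&\text{if $W_IdW_J$ is parallel;}\\0,&\text{otherwise.}\end{cases}
\end{equation*}
\end{defn}

We check that this map exists. As an $(H_I,H_J)$-bimodule, $H$ is the direct sum of the spans of the double cosets. The span of a parallel one is $H_IT_d$, which is free of rank one over $H_I$. We have $T_dv=\gamma(v)T_d$ for $v\in H_J$, where $\gamma:H_J\to H_I$ is the isomorphism with $\gamma(T_s)=T_{dsd^{-1}}$. Since $dw_Jd^{-1}=w_I$, we have $\gamma\theta_J=\theta_I\gamma$. Hence $f(uT_d)=\theta_I(u)T_d$ satisfies \eqref{tw} on this summand, as required.

\begin{prop}\label{p:closed}
We have $\phi_i\circ\partial=0$.
\end{prop}

\begin{proof}
Only two kinds of summands of $Q_{2i+1}$ have to be considered.

First take $C_I\ot_HC_K$ with $|I|=i$ and $|K|=i+1$. Let $e$ be minimal in $W_IeW_K$. By \eqref{bd}, the value of $\phi_i\circ\partial$ on $\om_IT_e\om_K$ is, up to sign,
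\begin{equation*}
\sum_{F=(J,x)}\ve_F\,\phi_i(\om_IT_{ex}\om_J)\,T_{\bar x}.
\end{equation*}
The term of $F$ vanishes unless $W_F=e^{-1}W_Ie$. If this holds, then $ex$ is the minimal element of the parallel double coset $exW_J$, and the term equals
\begin{equation*}
(eo_F/o_I)\,T_eT_xT_{\bar x}.
\end{equation*}
Suppose there is such a facet. Then $e^{-1}W_Ie\subset W_K$, so $W_F=W_L$ for some $L\subset K$ by \eqref{Kil}. By Lemma \ref{l:opp} there are exactly two such facets. They have the same product $T_xT_{\bar x}$ and opposite $o_F$, so their terms cancel.

Next take $C_K\ot_HC_J$ with $|K|=i+1$ and $|J|=i$, and let $e$ be minimal in $W_KeW_J$. The value on $\om_KT_e\om_J$ is
\begin{equation*}
\sum_{F=(I,x)}\ve_F\,T_x\,\phi_i(\om_IT_{\bar xe}\om_J).
\end{equation*}
The term of $F$ vanishes unless $w_KW_Fw_K=eW_Je^{-1}$. If this holds, then $\bar xe$ is the minimal element of the parallel double coset $W_I\bar xe$, and the term equals
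\begin{equation*}
(x\bar xe\,o_J/o_F)\,T_xT_{\bar x}T_e.
\end{equation*}
In this case $eW_Je^{-1}$ is a standard parabolic subgroup of $W_K$ by \eqref{Kil}, and hence so is $W_F$. By Lemma \ref{l:opp} there are again two terms. They have the same $x\bar x$, the same $T_xT_{\bar x}$ and opposite $o_F$, so they cancel.
\end{proof}

\subsection{The classes $c_i$}\label{ss:ci}
Let $B$ be a $k$-algebra and let $M$ be a complex of $(H,B)$-bimodules. The augmentation $Q\to H$ is a homotopy equivalence of right modules, so $Q\ot_HM\to M$ is a quasi-isomorphism. By Proposition \ref{p:closed}, the diagram
\begin{equation*}
M\xleftarrow{\ \sim\ }Q\ot_HM\xrightarrow{\ \phi_i\ot1\ }M[2i]
\end{equation*}
defines a morphism $c_i(M):M\to M[2i]$ in the derived category of $H\ot B^{\op}$. It is natural for morphisms in the derived category and commutes with shifts. It is zero for $i>r$.

By naturality the $c_i$ commute with each other. So $\Ext^*_{H\ot B^{\op}}(N,M)$ is a graded module over the polynomial ring $k[c_1,\dots,c_r]$, where $c_i$ acts by composition with $c_i(M)$ or, equivalently, with $c_i(N)$. Long exact sequences in either variable are linear over this ring.

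Taking $B=M=H$ gives the class $c_i=c_i(H)\in\HH^{2i}(H)$ of Theorem \ref{th:fg}. The action just described is the usual action of this Hochschild class.

\begin{lemma}\label{l:two}
The classes $c_i$ have the following properties.
\begin{enumerate}
\item For $J\subset S$, the restriction of $c_i(M)$ to $H_J$ is the morphism $c_i$, formed for the algebra $H_J$, of the restriction of $M$.
\item Let $W$ be finite and $r\ge1$. Let $Q'\subset Q$ be the sum of all $C_I\ot_HC_J$ with $(I,J)\ne(S,S)$. Then there is a distinguished triangle
\begin{equation*}
Q'\ot_HM\longrightarrow M\xrightarrow{\ c_r(M)\ }M[2r]\longrightarrow.
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Q^J$ be the complex $Q$ formed for $H_J$, using the induced order on $J$. The map $Q^J\to Q$ which sends $\om_Ih\om_{I'}$ to the element with the same name is a chain map of $H_J$-bimodules. It commutes with the augmentations, and with $\phi_i$ by Definition \ref{d:phi}.

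(2) The quotient $Q/Q'$ is $C_S\ot_HC_S$, placed in degree $2r$. This is a free right module on $\om_S1\om_S$, and $\phi_r$ sends that generator to $1$. So $\phi_r$ identifies $Q/Q'$ with $H[2r]$.
\end{proof}

\begin{exam}
If $S=\{s\}$, then $Q'$ consists of projective bimodules. So $c_1$ is a periodicity class of the algebra $k[T]/(T^2-a_sT-b_s)$.
\end{exam}

\begin{exam}[The group algebra]
Let $H=\ZZ[W]$. Then $C\ot_H\ZZ$ is the cellular chain complex of the Davis complex, whose cells are the cosets $wW_J$ with $J$ spherical, and $Q\ot_H\ZZ$ is identified with its tensor square. The cocycle $\phi_i$ takes the value $\pm1$ on a pair of $i$-cells with the same stabilizer, and $0$ on all other pairs. For $i=1$ these are the pairs of edges crossing the same wall. Thus $c_1(\ZZ)$ is obtained by squaring the wall-crossing class, keeping the terms in which the two walls agree, and summing over walls. By the cup product formula in \cite[\S2]{Y}, it is the class of $\epsilon^W_2(x,y)=\frac12(|x|+|y|-|xy|)$, up to sign. We will not use this identification.
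\end{exam}

\section{Finite generation}\label{s:fg}

By Lemma \ref{l:two}(2), the top class behaves like the Euler class of a sphere on which all stabilizers are proper parabolic subgroups. By Lemma \ref{l:two}(1), the top classes of those subgroups are restrictions of the lower $c_i$. This allows an induction with a Gysin sequence, in the spirit of \cite{Ve,Qu}.

\begin{prop}\label{p:fg}
Let $B$ be a $k$-algebra, and let $N,M$ be $(H,B)$-bimodules. Suppose that $N$ is finitely generated and projective over $B$. Suppose that a commutative Noetherian $k$-algebra $Z$ acts on $M$ by bimodule endomorphisms, and that $M$ is finitely generated over $Z$. Then
\begin{equation*}
E(N):=\Ext^*_{H\ot B^{\op}}(N,M)
\end{equation*}
is a finitely generated module over $Z[c_1,\dots,c_r]$.
\end{prop}

\begin{proof}
We use induction on $|S|$. If $S$ is empty, then $E(N)=\Hom_B(N,M)$ is a direct summand of a finite sum of copies of $M$.

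Let $S$ be nonempty. Call a bimodule {\em induced} if it has the form $H\ot_{H_J}N'$, where $J\ne S$ and $N'$ is an $(H_J,B)$-bimodule which is finitely generated and projective over $B$. Since $H$ is free as a right $H_J$-module, adjunction gives
\begin{equation*}
E(H\ot_{H_J}N')\cong\Ext^*_{H_J\ot B^{\op}}(N',M).
\end{equation*}
This isomorphism is natural for morphisms of $M$ in the derived category, so it is linear over $Z[c_1,\dots,c_r]$ by Lemma \ref{l:two}(1). The right side is finitely generated by the inductive hypothesis. As $Z[c_1,\dots,c_r]$ is Noetherian, the long exact sequences give:
\begin{itemize}
\item[$(*)$] if $X$ is a bounded complex whose terms are finite direct sums of induced bimodules, then $E(X)$ is finitely generated.
\end{itemize}

Suppose $W$ is infinite. Then every spherical $J$ is a proper subset, and $C_J\ot_HN=H\ot_{H_J}(\om_J\ot N)$ is induced. By Proposition \ref{p:res} we have $E(N)\cong E(C\ot_HN)$, and $(*)$ applies.

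Suppose $W$ is finite. We claim that $C_I\ot_HC_J\ot_HN$ is induced when $(I,J)\ne(S,S)$. As a right $B$-module, $C_J\ot_HN$ is a finite sum of copies of $N$, so the claim holds if $I\ne S$. If $I=S$, the bimodule is the twist by $\theta_S$ of the induced bimodule $C_J\ot_HN$. Since $\theta_S(H_J)=H_{w_SJw_S}$, this twist is induced as well.

So $E(Q'\ot_HN)$ is finitely generated by $(*)$. By Lemma \ref{l:two}(2), the quotient $E(N)/c_rE(N)$ embeds in $E(Q'\ot_HN)$, and is therefore finitely generated. Lift a finite set of homogeneous generators to $E(N)$. Since $E(N)$ lives in non-negative degrees and $c_r$ has positive degree, the lifts generate $E(N)$, by induction on the degree.
\end{proof}

\subsection{Proof of Theorem \ref{th:fg}}
Take $Z=k$ in Proposition \ref{p:fg}. Part (2) is the case $B=k$. Part (1) is the case $B=N=H$, because $H$ is free over $k$ and so $\HH^*(H,M)=\Ext^*_{H\ot H^{\op}}(H,M)$. \qed

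\begin{remark}
Suppose that $H$ is a finite module over a central Noetherian subalgebra $Z$. This is the case for affine Hecke algebras, by Bernstein's description of the center \cite[\S3]{Lu}. Then Proposition \ref{p:fg}, with $B=N=M=H$, shows that $\HH^*(H)$ is a finite module over $Z[c_1,\dots,c_r]$.
\end{remark}

\subsection{Complexity}
Let $W$ be finite and let $k$ be a field. Let $\Lambda$ be the quotient of $H$ by its radical. For a finite-dimensional $H$-module $N$, put $\beta_n(N)=\dim\Ext^n_H(N,\Lambda)$. The {\em complexity} $\cx(N)$ is the least $m\ge0$ with $\beta_n(N)=O(n^{m-1})$. It measures the growth of a minimal projective resolution of $N$, and it is zero exactly when that resolution is finite.

\begin{cor}\label{c:cx}
Let $W$ be finite, $k$ a field and $N$ a nonzero finite-dimensional $H$-module.
\begin{enumerate}
\item The $k[c_1,\dots,c_r]$-modules $\Ext^*_H(N,N)$ and $\Ext^*_H(N,\Lambda)$ both have Krull dimension $\cx(N)$. In particular $\cx(N)\le|S|$.
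\item If $\Ext^n_H(N,N)=0$ for all large $n$, then $N$ is projective.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Both modules are finitely generated, so the Krull dimension of the second is its rate of growth $\cx(N)$. A composition series of $N$ shows that the support of the first is contained in that of the second. Conversely, a polynomial which kills the identity of $N$ kills $\Ext^*_H(N,\Lambda)$.

(2) By (1), $N$ has finite projective dimension, so it is enough to see that $H$ is self-injective. The coefficient of $T_{w_S}$ in $T_xT_y$ is $0$ if $|x|+|y|<|w_S|$. If $|x|+|y|=|w_S|$, it is $1$ when $xy=w_S$ and $0$ otherwise. So this coefficient defines a nondegenerate form, and $H$ is a Frobenius algebra.
\end{proof}

\section{The dimension at a root of unity}\label{s:dim}

We keep the hypotheses of Theorem \ref{th:dim}. Let $W_J(\bq)=\sum_{w\in W_J}\bq^{|w|}$ be the Poincar\'e polynomial. It is the product of the polynomials
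\begin{equation*}
\qn{n}=1+\bq+\dots+\bq^{n-1}
\end{equation*}
as $n$ runs over the degrees of $W_J$ \cite[\S3.15]{Hu}. So its order of vanishing $\nu(J)$ at $\bq=q$ is the number of degrees of $W_J$ divisible by $\ell$. For $I\subset J$ we have $W_J(\bq)/W_I(\bq)=\sum_{x\in W_J\cap W^I}\bq^{|x|}$, and hence $\nu(I)\le\nu(J)$. By Corollary \ref{c:cx}, we have to show that $\cx(\one)=\nu(S)$.

\begin{prop}\label{p:upper}
We have $\cx(\one)\le\nu(S)$.
\end{prop}

\begin{proof}
We use induction on $|S|$, the case of empty $S$ being clear. Inducing from $H_J$ does not increase complexity, and twisting by an automorphism does not change it.

Suppose $\nu(J)=\nu(S)$ for some $J\ne S$. The vector $\sum_{x\in W^J}T_x\ot1$ spans a copy of $\one$ in $H\ot_{H_J}\one$. Its image under the natural map $H\ot_{H_J}\one\to\one$ is $\sum_{x\in W^J}q^{|x|}$, which is nonzero. So $\one$ is a direct summand of $H\ot_{H_J}\one$, and $\cx(\one)\le\nu(J)$.

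Otherwise $\nu(J)\le\nu(S)-1$ for all $J\ne S$. Then $C_J\ot_H\one=H\ot_{H_J}\theta_J^*\one$ has complexity at most $\nu(S)-1$ for these $J$. The remaining term of the resolution $C\ot_H\one$ of $\one$ is $\theta_S^*\one$, in degree $r$, and $\beta_n(\theta_S^*\one)=\beta_n(\one)$. Therefore
\begin{equation*}
\beta_n(\one)\le\beta_{n-r}(\one)+\sum_{J\ne S}\beta_{n-|J|}(C_J\ot_H\one).
\end{equation*}
The last sum is $O(n^{\nu(S)-2})$, and is eventually zero if $\nu(S)=1$. Hence $\beta_n(\one)=O(n^{\nu(S)-1})$.
\end{proof}

For the opposite inequality we deform the parameter. Let $\cO=k[[t]]$ and $\bq=q+t$. Let $H'$ be the Hecke algebra over $\cO$ with parameters $(\bq-1,\bq)$, and let $\one'$ be the $H'$-module $\cO$ on which $T_s$ acts by $\bq$. From now on $C$, $Q$, $\phi_i$ and $c_i$ refer to $H'$. We need one fact about degrees, which is checked in \S\ref{ss:cases}.

\begin{lemma}\label{l:deg}
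Every nonempty $J\subset S$ has a subset $I$ with $|I|=|J|-1$ and $\nu(I)\ge\nu(J)-1$.
\end{lemma}

\begin{prop}\label{p:kill}
We have $t\,c_i(\one')=0$ for all $i\ge1$.
\end{prop}

\begin{proof}
We construct an $H'$-linear map $\psi:Q_{2i-1}\ot_{H'}\one'\to\one'$ with $\psi\circ\partial=t\phi_i$. Here and below we omit the generator of $\one'$ from the notation.

Each $\theta_J(T_s)$ acts on $\one'$ by $-1$. So the restriction of $\psi$ to the summand indexed by $(I,J)$ is the same as a linear form $h\mapsto\psi(\om_Ih\om_J)$ on $H'$ which changes sign under left multiplication by $T_s$, $s\in I$, and under right multiplication by $T_s$, $s\in J$. By the quadratic relation, this says exactly that
\begin{equation}\label{const}
(-1)^{|w|}\,\psi(\om_IT_w\om_J)\ \text{ depends only on }W_IwW_J.
\end{equation}
Hence the values at the minimal elements of the double cosets can be chosen freely.

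Call a subset of $J$ {\em good} if it is as in Lemma \ref{l:deg}, and let $m_J\ge1$ be the number of good subsets. For $I'\subset J$ with $|I'|=|J|-1$, put
\begin{equation*}
\lambda(J,I')=(-1)^{|w_J|-|w_{I'}|}\,\frac{t}{m_J}\,\frac{W_{I'}(\bq)}{W_J(\bq)}\in\cO
\end{equation*}
if $I'$ is good, and $\lambda(J,I')=0$ otherwise. This depends only on the isomorphism classes of the Coxeter systems $(W_J,J)$ and $(W_{I'},I')$.

Let $\psi$ vanish on the summand $(I,J)$ unless $|I|=i-1$ and $|J|=i$. In that case, for $d$ minimal in $W_IdW_J$, let
\begin{equation*}
\psi(\om_IT_d\om_J)=\begin{cases}\lambda(J,I')\,\ve(J,I')\,(do_{I'}/o_I)\,\bq^{|d|},&\text{if }I':=d^{-1}Id\subset J;\\0,&\text{otherwise.}\end{cases}
\end{equation*}
Thus $\psi(\om_IT_w\om_J)=0$ unless $w^{-1}W_Iw\subset W_J$, and then $W_IwW_J=wW_J$. Both $\psi\circ\partial$ and $\phi_i$ vanish outside the following two kinds of summands.

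\smallskip
{\em The summands $(K,J)$ with $|K|=|J|=i$.} Let $e$ be minimal in $W_KeW_J$, and put $L=K\cap eJe^{-1}$. By \eqref{bd},
\begin{equation}\label{sumA}
\psi\partial(\om_KT_e\om_J)=\sum_{F=(I,x)}\ve_F\,\bq^{|x|}\,\psi(\om_IT_{\bar xe}\om_J).
\end{equation}
By \eqref{Kil}, the term of $F$ vanishes unless $w_KW_Fw_K\subset W_L$. If $|L|<i-1$, there is no such facet, and $\phi_i(\om_KT_e\om_J)=0$ too.

Suppose $|L|=i-1$, so that again $\phi_i(\om_KT_e\om_J)=0$. Comparing ranks, the condition on $F$ is $W_F=w_KW_Lw_K$. By Lemma \ref{l:opp} it holds for two facets, for which $(x,\bar x)$ is $(1,z)$ and $(z,1)$, where $z=w_Kw_L$. In both cases $\bar xe$ is minimal in $\bar xeW_J$. Indeed, for $s\in J$ the positive root $e\alpha_s$ either lies outside $V_K$, or lies in $V_L$ by \eqref{Kil}, and $z$ sends all such roots to positive roots. So in both cases $d=\bar xe$ and $I'=e^{-1}Le$, and the term of $F$ is
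\begin{equation*}
\lambda(J,I')\,\ve(J,I')\,(ze\,o_{I'}/o_F)\,\bq^{|z|+|e|}.
\end{equation*}
The two terms cancel, since $o_{F^*}=-o_F$.

Suppose $L=K$, so that $eJe^{-1}=K$. Then $\bar xe\in eW_J$, and \eqref{const} gives $\psi(\om_IT_{\bar xe}\om_J)=(-1)^{|\bar x|}\psi(\om_IT_e\om_J)$. For $I'=e^{-1}Ie$ we have
\begin{equation*}
\ve(K,I)\,\ve(J,I')\,(eo_{I'}/o_I)=eo_J/o_K,\qquad |x|+|\bar x|=|w_J|-|w_{I'}|.
\end{equation*}
Summing first over $x$ and then over $I$, we find that \eqref{sumA} equals
\begin{equation*}
(eo_J/o_K)\,\bq^{|e|}\sum_{I'}(-1)^{|w_J|-|w_{I'}|}\lambda(J,I')\frac{W_J(\bq)}{W_{I'}(\bq)}=t\,(eo_J/o_K)\,\bq^{|e|}.
\end{equation*}
This is $t\phi_i(\om_KT_e\om_J)$.

\smallskip
{\em The summands $(I,K)$ with $|I|=i-1$ and $|K|=i+1$.} Here $\phi_i=0$. Let $e$ be minimal in $W_IeW_K$. Up to sign, $\psi\partial(\om_IT_e\om_K)$ is
\begin{equation*}
\sum_{F=(J,x)}\ve_F\,\psi(\om_IT_{ex}\om_J)\,\bq^{|\bar x|}.
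\end{equation*}
The term of $F$ vanishes unless $e^{-1}W_Ie\subset W_F$, a condition which is the same for $F$ and $F^*$. Assume it holds. Then $L=e^{-1}Ie$ is a subset of $K$ by \eqref{Kil}, and we have $d=ex$ and $I'=x^{-1}Lx$. The term of $F$ is
\begin{equation*}
\sigma_F\,\lambda(J,I')\,\bq^{|e|+|w_K|-|w_J|},\qquad\text{where }\sigma_F=\ve_F\,\ve(J,I')\,(ex\,o_{I'}/o_I).
\end{equation*}
The factor after $\sigma_F$ is the same for $F$ and $F^*$, since the Coxeter systems involved are isomorphic. The set $\{x\alpha_s\}_{s\in J}$ consists of the $\alpha_s$, $s\in L$, and one further root $\rho_F$. We have
\begin{equation*}
o_F=\ve_F\,\ve(J,I')\,\rho_F\wedge xo_{I'}=\sigma_F\,\rho_F\wedge e^{-1}o_I.
\end{equation*}
By Lemma \ref{l:opp}, $\rho_{F^*}=\rho_F$ and $o_{F^*}=-o_F$. So $\sigma_{F^*}=-\sigma_F$, and the terms cancel in pairs.
\end{proof}

\subsection{Proof of Theorem \ref{th:dim}}
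Let $m=\cx(\one)$. By Proposition \ref{p:upper} it remains to show that $m\ge\nu(S)$. We adapt an argument of Carlson \cite{Ca}, which bounds the order of a finite group by the exponents of a system of parameters.

Regard $\Lambda$ as an $H'$-module. Reducing a projective resolution of $\one'$ modulo $t$ shows that $E=\Ext^*_{H'}(\one',\Lambda)$ has dimension $\beta_n(\one)$ in degree $n$. By Theorem \ref{th:fg}, $E$ is finitely generated over $\cO[c_1,\dots,c_r]$. It is killed by $t$, so it is a finitely generated $k[c_1,\dots,c_r]$-module, of Krull dimension $m$. Choose homogeneous $z_1,\dots,z_m\in k[c_1,\dots,c_r]$ of positive degree such that $E/(z_1,\dots,z_m)E$ is finite-dimensional.

Put $X_0=\one'$, and choose distinguished triangles
\begin{equation*}
X_j\longrightarrow X_{j-1}\xrightarrow{\ z_j\ }X_{j-1}[\deg z_j]\longrightarrow\qquad(1\le j\le m)
\end{equation*}
in the bounded derived category of finitely generated $H'$-modules. Up to shifts, $\Ext^*_{H'}(X_j,\Lambda)$ is an extension of the kernel and the cokernel of $z_j$ on $\Ext^*_{H'}(X_{j-1},\Lambda)$. So $\Ext^*_{H'}(X_m,\Lambda)$ is finitely generated and is supported on the common zeros of $z_1,\dots,z_m$ in the support of $E$. It is therefore finite-dimensional. The ring $H'$ is semiperfect, and $\Lambda$ is its quotient by its radical. Hence a minimal projective resolution of $X_m$ is bounded, and we may take $X_m$ to be a bounded complex of finitely generated projective modules.

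Let $f:\one'\to X_{j-1}$ be any morphism. By naturality and Proposition \ref{p:kill},
\begin{equation*}
z_j(X_{j-1})\circ tf=f[\deg z_j]\circ t\,z_j(\one')=0.
\end{equation*}
So $tf$ lifts to $X_j$. Starting from the identity of $\one'$, we conclude that multiplication by $t^m$ on $\one'$ factors through $X_m$.

As $\bq$ is a unit, $H'$ is a symmetric $\cO$-algebra \cite[\S8.1]{GP}, that is, $H'\cong\Hom_\cO(H',\cO)$. It follows that $\Ext^n_{H'}(\one',H')=\Ext^n_\cO(\cO,\cO)=0$ for $n>0$. Thus the morphism $\one'\to X_m$ is represented by a chain map, and so is $X_m\to\one'$. Consequently $t^m$ factors through the degree zero term of $X_m$, and hence through a free $H'$-module.

Every homomorphism $\one'\to H'$ sends $1$ to a multiple of $\sum_wT_w$. Every homomorphism $H'\to\one'$ sends $\sum_wT_w$ to a multiple of $W_S(\bq)$. Therefore $t^m\in W_S(\bq)\,\cO=t^{\nu(S)}\cO$, which gives $m\ge\nu(S)$. \qed

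\subsection{Proof of Lemma \ref{l:deg}}\label{ss:cases}
The function $\nu$ is additive over irreducible components, so we may assume that $W_J$ is irreducible. The table lists a maximal parabolic subgroup $W_I$ for each type, together with the quotient of the Poincar\'e polynomials; see \cite[\S3.7]{Hu} for the degrees. This $I$ works unless $q$ is a multiple root of the quotient. The fourth column lists all cases where that happens. The last two columns give a second maximal parabolic subgroup $W_{I'}$ which works in those cases.

\begin{center}
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|c|c|c|c|c}
$W_J$ & $W_I$ & $W_J(\bq)/W_I(\bq)$ & multiple root & $W_{I'}$ & $\nu(J),\nu(I')$\\ \hline
$A_n$ & $A_{n-1}$ & $\qn{n+1}$ & none & & \\
$B_n$ & $B_{n-1}$ & $\qn{2n}$ & none & & \\
$D_n$ & $D_{n-1}$ & $\qn{n}(1+\bq^{n-1})$ & $\ell=2$, $n$ even & $A_1\times D_{n-2}$ & $n,\ n-1$\\
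$E_6$ & $D_5$ & $\qn{9}\qn{12}/\qn{4}$ & $\ell=3$ & $A_5$ & $3,\ 2$\\
$E_7$ & $E_6$ & $\qn{14}(1+\bq^5)(1+\bq^9)$ & $\ell=2$ & $D_6$ & $7,\ 6$\\
$E_8$ & $E_7$ & $\qn{30}(1+\bq^{10})\qn{24}/\qn{6}$ & $\ell=4$ & $D_7$ & $4,\ 3$\\
$F_4$ & $B_3$ & $\qn{12}(1+\bq^4)$ & none & & \\
$H_3$ & $I_2(5)$ & $\qn{6}(1+\bq^5)$ & $\ell=2$ & $A_1\times A_1$ & $3,\ 2$\\
$H_4$ & $H_3$ & $\qn{30}(1+\bq^6)(1+\bq^{10})$ & $\ell=4$ & $A_3$ & $2,\ 1$\\
$I_2(n)$ & $A_1$ & $\qn{n}$ & none & &
\end{tabular}
\end{center}
Here $A_0$ is the trivial group, $B_1=A_1$, $D_2=A_1\times A_1$ and $D_3=A_3$. \qed

\begin{remark}
If all degrees of $W$ are even and $\ell=2$, then Theorem \ref{th:dim} gives Krull dimension $r$. In that case $c_1,\dots,c_r$ are algebraically independent, so the number of classes in Theorem \ref{th:fg} cannot be lowered in general.
\end{remark}

\end{document}
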